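\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\spp}{\textsf{3-SP}}

\title{Semi-Streaming $3$-Set Packing in a Single Pass:\\ Greedy Is Not Optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a single-pass semi-streaming algorithm that beats Greedy for $3$-set packing (\spp), the problem of finding a largest matching in a hypergraph with edges of size at most three. The problem includes $3$-dimensional matching. Greedy is $\frac13$-approximate, and its analogue for graphs was recently proved optimal among single-pass semi-streaming algorithms. Our algorithm is deterministic, works for every arrival order, uses $O(n\log n)$ bits, and is $\frac{1}{2.97}$-approximate. It finishes with an exhaustive search of the stored edges. A variant that finishes in randomized polynomial time is $\frac1{2.997}$-approximate in expectation. To our knowledge, these are the first single-pass guarantees above $\frac13$ for adversarial streams.

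The algorithm stores an edge when a convex function of the current degrees, summed over its vertices, is below a threshold. We prove that this rule also enforces Edmonds' odd-set inequalities on pairs of vertices, and that these inequalities allow the stored edges to be rounded with almost no loss.
\end{abstract}

\section{Introduction}

Given a hypergraph $G=(V,E)$ on $n$ vertices whose edges have at most three vertices, the \textsf{3-Set Packing} (\spp) problem asks for a largest collection of pairwise disjoint edges. It contains \textsf{Maximum Matching} in graphs and \textsf{3-Dimensional Matching}, and it is NP-hard. We study \spp{} in the single-pass \emph{semi-streaming} model~\cite{FKMSZ}, where the edges arrive in adversarial order and memory is nearly linear in $n$.

The Greedy algorithm keeps each edge that is disjoint from those already kept. It is $\frac1k$-approximate for edges of size at most $k$. For $k=2$, whether one pass permits anything better was open for two decades, until Assadi, Jiang and Xiang~\cite{AJX1,AJX2} proved that it does not, even with unlimited computation. For $k\ge3$, Greedy has remained the best single-pass algorithm we know of. This raises the question of whether it is optimal for hypergraphs as well. We show that it is not, already for $k=3$.

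\paragraph{Algorithmic Contributions}
Our main result is a deterministic $\frac1{2.97}$-approximate algorithm that stores $O(n)$ edges (Theorem~\ref{thm:main}). Its post-processing takes exponential time but stays within the space bound, so it belongs to the model of the lower bound in~\cite{AJX2}. A ratio above $\frac13$ is also attainable with polynomial-time post-processing (Theorem~\ref{thm:poly}).

A standard primal-dual rule suggests a \emph{fractional} ratio of about $\frac1{2.84}$. The difficulty is rounding: the integrality gap of \spp{} is $\frac73$~\cite{Furedi}, far more than we can afford. We prove two facts that remove this loss. First, a fractional matching with small edge values can be rounded almost without loss if its projection onto vertex pairs obeys the odd-set inequalities (Lemma~\ref{lem:round}). Second, our rule satisfies all these inequalities without ever testing them (Lemma~\ref{lem:odd}).

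Our results concern the unweighted problem with $k=3$. The constant in the space bound is very large, and we make no claim of practicality.

\section{Preliminaries}

\paragraph{Notation}
We identify a hypergraph with its edge set and write $\nu(G)$ for the size of its largest matching. The \emph{degree} of a vertex and the \emph{codegree} of a pair of vertices count the edges containing them. We assume that input edges have exactly three vertices. A smaller edge can be padded with new vertices used nowhere else, which need names only if the edge is stored.

\paragraph{Fractional Matchings}
For nonnegative edge weights $t$, let $|t|=\sum_e t_e$. The \emph{load} of a vertex $v$ is $\sum_{e\ni v}t_e$, and the \emph{weight of a pair} $\{u,v\}$ is $\sum_{e\supseteq\{u,v\}}t_e$. We call $t$ a \emph{fractional matching} if all loads are at most $1$.

By Edmonds' theorem~\cite{Edmonds}, a fractional matching of a graph is a convex combination of matchings if every odd vertex set $S$ spans weight at most $(|S|-1)/2$. Such a combination can be found in polynomial time~\cite{GLS}.

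We call a set $H$ of distinct triples \emph{$D$-admissible} if
\begin{enumerate}
\item[(A1)] every vertex has degree at most $D$, and
\item[(A2)] for every odd set $S$ with $|S|\ge3$, at most $D(|S|-1)/2$ edges have two or more vertices in $S$.
\end{enumerate}
Subsets of a $D$-admissible set are $D$-admissible.

\paragraph{Semi-Streaming Model}
The algorithm reads $E$ once, in an arbitrary order, using $O(n\operatorname{polylog}n)$ bits. It then outputs a matching. The model places no limit on running time.

\section{Related Work}

\paragraph{Matchings in the Semi-Streaming Model}
Paz and Schwartzman~\cite{PS} obtained a $\frac1{2+\eps}$-approximation for weighted graphs, and Ghaffari and Wajc~\cite{GW} analyzed it by the primal-dual method. Versions for $b$-matchings~\cite{LW} and disjoint matchings~\cite{FSPHK} add dual variables for retained edges, as our analysis does. The closest streaming result is by Reinst\"adtler et al.~\cite{RFPUS}, who obtain $\frac1{k(1+\eps)}$ for weighted hypergraphs with edges of size at most $k$. Sparsifying by a condition on the degrees of an edge's endpoints is familiar from Bernstein and Stein~\cite{BS}.

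\paragraph{Online Hypergraph Matching}
No deterministic online algorithm beats $\frac1k$. Tr\"obst and Udwani~\cite{TU} showed that randomized ones cannot beat $\frac{2+o(1)}k$. Fractional algorithms do much better, using exponential vertex prices~\cite{BN,TU}, and our storage rule is of this type. Borst, Kashaev and Koh~\cite{BKK} determined the fractional ratio for $k=3$ under vertex arrivals and asked whether an integral online algorithm can beat Greedy. We round after the stream has ended, so we do not address their question.

\paragraph{Offline Algorithms and Rounding}
Cygan~\cite{Cygan} gave a polynomial-time $\frac1{4/3+\eps}$-approximation for \spp{} for every fixed $\eps>0$. Extending work of Frankl, R\"odl and Pippenger, Kahn~\cite{Kahn} showed that fractional matchings with small pair weights round almost without loss. Kahn and Kayll~\cite{KK} allowed large pair weights, for covers, under local matching-polytope conditions. Lemma~\ref{lem:round} is a packing counterpart of their theorem for triples. We prove it directly, using a local form of the swap rounding of Chekuri, Vondr\'ak and Zenklusen~\cite{CVZ}.

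\section{A Primal-Dual Approach}

We begin with the intuition. The algorithm stores a set $H$ of edges, each regarded as having value $1/D$ for a large constant $D$. A vertex of degree $d(v)$ in $H$ has price $\phi(v)=f(d(v)/D)$, and an arriving edge is stored if its prices sum to less than $1$.

With $f(t)=t$, each stored edge raises the total price by three times its value, which is the ratio of Greedy. A convex $f$ makes lightly loaded vertices cheaper. The three vertices of a stored edge cannot all be heavily loaded, so the total price rises more slowly. For $1<q\le\frac32$ we use
\[
f(t)=f_q(t)=\frac{q^t-1}{q-1}.
\]

\begin{algorithm}[h]
\caption{Semi-Streaming \spp}\label{alg}
\textbf{Input:} A stream of edges $E$, a constant $q\in(1,\frac32]$, and an integer $D\ge100$\\
\textbf{Output:} A matching
\begin{algorithmic}[1]
\State $H\gets\emptyset$; all $d(v)$ and $\phi(v)$ are $0$ \Comment{Initialization}
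\For{$e\in E$} \Comment{Streaming Phase}
  \If{$e\notin H$ and $\sum_{v\in e}\phi(v)<1$}
    \State $H\gets H\cup\{e\}$
    \State $\forall v\in e$: $d(v)\gets d(v)+1$; $\phi(v)\gets f(d(v)/D)$
  \EndIf
\EndFor
\State \Return a maximum matching of $H$ \Comment{Post-Processing}
\end{algorithmic}
\end{algorithm}

\subsection{Analysis of the Algorithm}

We first bound the optimum by a dual solution. We then show that $H$ is $D$-admissible and use this to find a large matching in it. Unless we say otherwise, $H$, $d$ and $\phi$ have their final values. Define
\[
\alpha=\frac{q+2}{q-1}\,D\,(q^{1/D}-1),\qquad \sigma=1-3f(\tfrac13),\qquad \lambda=f'(\tfrac13).
\]
As $D\to\infty$, $\alpha$ decreases to $\frac{q+2}{q-1}\ln q$. For $e\in H$, let
\[
s(e)=\sum_{v\in e}\frac{d(v)}D,\qquad r(e)=\max\{0,\,1-s(e)\},
\]
and write $r(F)=\sum_{e\in F}r(e)$.

\subsubsection{Dual Feasibility}

A discarded edge has total price at least $1$, because prices never fall. A stored edge may have a smaller total price. We cover its shortfall by an edge variable
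\[
z(e)=\max\Big\{0,\,1-\sum_{v\in e}\phi(v)\Big\}.
\]

\begin{lemma}\label{lem:dual}
Every matching $O$ of $G$ satisfies
\[
|O|\le\alpha\,\frac{|H|}D+\sigma\,|O\cap H|+\lambda\,r(O\cap H).
\]
\end{lemma}
\begin{proof}
The edges of $O$ are disjoint and $z$ vanishes outside $H$. Hence
\[
|O|\le\sum_v\phi(v)+\sum_{e\in O\cap H}z(e).
\]
Storing $e$ raises $\phi(v)$ by $(q^{1/D}-1)(\phi(v)+\frac1{q-1})$ for each $v\in e$. The three old prices sum to less than $1$, so the total rise is at most $(q^{1/D}-1)(1+\frac3{q-1})=\alpha/D$. Thus $\sum_v\phi(v)\le\alpha|H|/D$.

For $e\in H$, convexity and monotonicity of $f$ give
\[
\sum_{v\in e}\phi(v)\ge3f\big(s(e)/3\big)\ge3f(\tfrac13)-\lambda r(e).
\]
Since $\sigma\ge0$, it follows that $z(e)\le\sigma+\lambda r(e)$.
\end{proof}

\subsubsection{Odd-Set Inequalities}

\begin{lemma}\label{lem:odd}
The set $H$ stored by Algorithm~\ref{alg} is $D$-admissible.
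\end{lemma}
\begin{proof}
A vertex of degree $D$ has price $1$ and receives no further edge. This proves (A1).

For $t\in[0,1]$, $f_q(t)$ is the slope of the chord of the concave function $x\mapsto x^t$ over $[1,q]$. Hence $f_q(t)\ge f_{3/2}(t)$. So if $x,y$ are two vertices of an edge about to be stored, their current degrees satisfy
\[
(3/2)^{d(x)/D}+(3/2)^{d(y)/D}<5/2.
\]
We draw two consequences. The first follows from convexity and $2\log_{3/2}\frac54<1.101$. The second follows by bounding the two terms below by their tangents at the exponents $1$ and $0$, respectively:
\begin{equation}\label{eq:pair}
d(x)+d(y)\le1.101D,\qquad D-d(x)\ge\tfrac23d(y).
\end{equation}

Fix $S$ with $|S|\ge3$. From each stored edge with at least two vertices in $S$, choose two such vertices and call the pair a \emph{link}. Links arrive in stream order. Let $h(x)\le d(x)$ be the current number of links at $x$. The \emph{deficit} of a set $X\subseteq S$ is $\sum_{x\in X}(D-h(x))$, a sum of nonnegative terms. To prove (A2), it suffices to show that the final deficit of $S$ is at least $D$.

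Put $\Lambda=0.899D-2$. By~\eqref{eq:pair}, just after a link $xy$ arrives,
\begin{enumerate}
\item[(a)] the deficit of $\{x,y\}$ is at least $\Lambda$, and
\item[(b)] the deficit of $\{x\}$ is at least $\frac23h(y)-\frac53$.
\end{enumerate}
We may assume that there is a link. Let $uv$ be the last one. By (a), the final deficit of $\{u,v\}$ is at least $\Lambda$. Let $\Delta$ be the final deficit of the nonempty set $W=S\setminus\{u,v\}$.

Consider the moment just after the last link inside $W$, or the start of the stream if there is none. At that moment $W$ has deficit at least $\Lambda$. Let $a_u$ and $a_v$ count the later links joining $W$ to $u$ and to $v$. Then
\[
\Delta\ge\Lambda-a_u-a_v.
\]
Name $u$ and $v$ so that the last of these links, if any, is at $v$. Apply (b) to it, with $y=v$. Also apply (b) to the last of them at $u$, after which at most $a_v$ links touch $W$. This gives
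\[
\Delta\ge\tfrac23a_v-\tfrac53,\qquad \Delta\ge\tfrac23a_u-\tfrac53-a_v.
\]
Each inequality is trivial if the link in question does not exist.

With $\Delta'=\Delta+\frac53$, we get $a_v\le1.5\Delta'$ and $a_u\le3.75\Delta'$. Therefore $\Lambda\le6.25\Delta'$, that is, $\Delta\ge0.16\Lambda-\frac53$. The final deficit of $S$ is at least
\[
1.16\Lambda-\tfrac53\ge1.04D-4\ge D,
\]
because $D\ge100$.
\end{proof}

\subsubsection{Approximation Ratio}

We prove the following lemma in Section~\ref{sec:round}.

\begin{lemma}\label{lem:round}
For every $\eps\in(0,1)$ there is a $D_0$ such that the following holds for every fixed $D\ge D_0$. Given a $D$-admissible set $H$, a randomized polynomial-time algorithm finds a matching in $H$ of expected size at least $(1-\eps)|H|/D$.
\end{lemma}

It lets us collect the first and third terms of Lemma~\ref{lem:dual} in a single matching.

\begin{lemma}\label{lem:extend}
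Let $D\ge D_0$, and let $F\subseteq H$ be a matching whose edges all have $r(e)>0$. In randomized polynomial time, $F$ can be extended to a matching in $H$ of expected size at least $(1-\eps)|H|/D+r(F)$.
\end{lemma}
\begin{proof}
Delete from $H$ every edge that meets an edge of $F$. This removes at most $D\sum_{e\in F}s(e)$ edges, and the rest is $D$-admissible by Lemma~\ref{lem:odd}. Round the rest by Lemma~\ref{lem:round} and add $F$. The expected size is at least
\[
(1-\eps)\frac{|H|}D-\sum_{e\in F}s(e)+|F|=(1-\eps)\frac{|H|}D+r(F).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:main}
For $q=\frac32$ and a sufficiently large constant $D$, Algorithm~\ref{alg} returns a $\frac1{2.97}$-approximate solution to \spp{} on every stream.
\end{theorem}
\begin{proof}
Let $O$ be a maximum matching of $G$. Clearly $\nu(H)\ge|O\cap H|$. Applying Lemma~\ref{lem:extend} to $F=\{e\in O\cap H:r(e)>0\}$ gives
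\[
\nu(H)\ge(1-\eps)|H|/D+r(O\cap H).
\]
For $q=\frac32$ we have $\lambda<1<\alpha$, so Lemma~\ref{lem:dual} yields
\[
|O|\le\Big(\frac{\alpha}{1-\eps}+\sigma\Big)\nu(H).
\]
As $\eps\to0$ and $D\to\infty$, the factor tends to
\[
7\ln\tfrac32+7-6\big(\tfrac32\big)^{1/3}=2.96997\ldots<2.97.\qedhere
\]
\end{proof}

\subsubsection{Time and Space Complexity}

Every stored edge meets one of the $3\nu(G)$ vertices of a maximum matching. By (A1), $|H|\le3D\nu(G)$. We keep only $H$ and the nonzero degrees, which take $O(\nu(G)\log n)=O(n\log n)$ bits.

The price test depends only on three integers between $0$ and $D$, so it is a lookup in a fixed table. With balanced search trees, each edge takes $O(\log n)$ time. The post-processing enumerates the subsets of $H$, in exponential time and within the same space bound.

\section{A Matching-Polytope Based Rounding}\label{sec:round}

We now prove Lemma~\ref{lem:round}. The plan has three steps.
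\begin{enumerate}
\item Identify the pairs of large codegree, which form a graph of bounded degree.
\item Choose a random matching of these pairs, with distant choices independent.
\item Contract the chosen pairs and round the remaining hypergraph, whose pair weights are small.
\end{enumerate}
We first prepare the tools for the last two steps.

\subsection{Rounding with Small Pair Weights}

\begin{observation}\label{obs:trim}
Let $\theta>0$ and let $t$ be a random nonnegative edge weighting. Suppose that the load of each vertex $v$ is at most a random variable $Z_v$ with $\E Z_v\le1+\theta$. Then we can compute a fractional matching $t'\le t$ with
\[
\E|t'|\ge\frac{\E|t|-\theta^{-1}\sum_v\Var Z_v}{1+2\theta}.
\]
\end{observation}
\begin{proof}
Lower weights until all loads are at most $1+2\theta$, and then divide by $1+2\theta$. The weight removed at $v$ is at most $\max\{0,Z_v-1-2\theta\}\le(Z_v-\E Z_v)^2/\theta$.
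\end{proof}

The next lemma is a case of Kahn's theorem~\cite{Kahn}. We include the usual nibble argument because we need the algorithm.

\begin{lemma}\label{lem:nibble}
For every $\theta\in(0,1)$ there is a $\kappa=\kappa(\theta)>0$ with the following property. Let $t$ be a fractional matching, with all pair weights at most $\kappa$, of a hypergraph with edges of size two or three. Then a matching of expected size at least $(1-\theta)|t|$ can be found in the support of $t$ in randomized polynomial time.
\end{lemma}
\begin{proof}
Put $\beta=\theta/6$ and let $\ell_v$ be the load of $v$. In one round, select each edge independently with probability $\beta t_e$, and keep the selected edges that meet no other selected edge. In expectation we keep at least $\beta(1-3\beta)|t|$ edges.

Let $I_v$ indicate that $v$ lies in no selected edge, and let $p_v=\E I_v\ge1-\beta$. For a set $X$ of at most four vertices,
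\begin{equation}\label{eq:corr}
\E\prod_{v\in X}\frac{I_v}{p_v}=\prod_{e:\,|e\cap X|\ge2}(1-\beta t_e)^{1-|e\cap X|}\in[1,\,1+O(\kappa)].
\end{equation}
Define $\tilde t_e=(1-\beta)\,t_e\prod_{v\in e}I_v/p_v$. Then $\tilde t\le2t$ and $\E|\tilde t|\ge(1-\beta)|t|$. The new load of $v$ is at most
\[
Z_v=\sum_{e\ni v}t_e\prod_{u\in e\setminus\{v\}}\frac{I_u}{p_u},
\]
and $\E Z_v\le1+O(\kappa)$.

If $e\cap e'=\{v\}$, then by~\eqref{eq:corr} the corresponding terms of $Z_v$ have covariance at most $O(\kappa)t_et_{e'}$. All other pairs of terms have covariance at most $O(1)t_et_{e'}$, and for them the products $t_et_{e'}$ sum to at most $2\kappa\ell_v$. Hence $\Var Z_v=O(\kappa\ell_v)$.

Apply Observation~\ref{obs:trim} with parameter $\sqrt\kappa$. We obtain a fractional matching that avoids all selected edges, has pair weights at most $2\kappa$, and has expected weight at least $(1-\beta-O(\sqrt\kappa))|t|$.

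Run $J$ such rounds, where $(1-\beta)^J\le\theta/4$. The kept edges form a matching. As $\kappa\to0$, our lower bound on its expected size tends to $(1-3\beta)(1-(1-\beta)^J)|t|$. This coefficient exceeds $1-\theta$.
\end{proof}

\subsection{Merging Matchings Locally}

\begin{lemma}\label{lem:merge}
For every $\theta\in(0,1)$ and every power of two $Q\ge2$ there is an $R\ge1$ with the following property. Let $N_1,\dots,N_Q$ be matchings in a graph $\Gamma$, and let $y_p$ be the fraction of them that contain the edge $p$. Then we can sample a matching $N$ such that
\begin{enumerate}
\item[(i)] $(1-\theta)y_p\le\Pr[p\in N]\le y_p$ for every edge $p$, and
\item[(ii)] for vertex sets at pairwise distance more than $R$ in $\Gamma$, the sets of edges of $N$ touching them are mutually independent.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $j=\log_2Q$ and $\beta=\theta/(2j)$, and choose an integer $L$ with $(1-\beta)^L\le\beta/2$.

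To merge two matchings $A$ and $A'$, delete each edge of $A\cup A'$ independently with probability $\beta$. The remaining components are paths and even cycles. Discard those with more than $2L$ edges. In each other component, keep either the edges of $A$ or those of $A'$, according to a fair coin attached to its first edge in a fixed order. The result is a matching.

An undeleted edge is discarded only if the next $L$ edges on one of its two sides are all undeleted. So an edge of $A\cup A'$ reaches the coin toss with probability at least $1-\beta-2(1-\beta)^L\ge1-2\beta$. It is then kept with probability $\frac12$ if it lies in one of the matchings, and surely if it lies in both.

Merge $N_1,\dots,N_Q$ along a complete binary tree of depth $j$, using fresh randomness for each merge. Since $(1-2\beta)^j\ge1-\theta$, we obtain (i).

In one merge, the outcome at $p$ depends only on the inputs and random choices at edges within distance $2L$ of $p$ in the line graph of $\Gamma$. Thus the edges of $N$ at a vertex $v$ are determined by independent choices at edges whose ends lie within distance $2Lj+1$ of $v$. Taking $R=4Lj+2$ gives (ii).
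\end{proof}

\subsection{Proof of Lemma~\ref{lem:round}}

Fix a rational $0<\theta\le\eps/9$ and let $m=|H|/D$.

\paragraph{Constants}
For $\delta\in(0,1)$, choose the following constants in order. Let $Q\ge(6/(\delta\theta))^2$ be a power of two, and let $R$ be given by Lemma~\ref{lem:merge}. Put $B=(2/\delta)^{R+1}$ and $C=Q/\theta^3$. Finally, choose $\eta=\eta(\delta)\in(0,\delta)$ so that
\begin{equation}\label{eq:eta}
12B\eta/\delta\le\theta,\qquad 6BC^2\eta\le\theta^2,\qquad C\eta\le\kappa(\theta).
\end{equation}
Let $\delta_0=\frac12$, $\delta_{i+1}=\eta(\delta_i)$, $J=\lceil3/\theta\rceil$ and $D_0=1/\delta_J$.

\paragraph{Step 1: Separating the Codegrees}
An edge contains three pairs. So for some $0\le i<J$, at most $\theta|H|$ edges contain a pair with codegree in $(\delta_{i+1}D,\delta_iD]$. Call such pairs \emph{medium}, and use the constants belonging to $\delta=\delta_i$. In particular, $\eta=\delta_{i+1}$ and $\eta D\ge1$.

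Call a pair \emph{heavy} if its codegree exceeds $\delta D$, and let $\Gamma$ be the graph of heavy pairs. It has maximum degree at most $2/\delta$ and at most $3m/\delta$ edges. Two vertices are \emph{close} if their distance in $\Gamma$ is at most $R$. Each vertex is close to at most $B$ vertices, including itself.

In each edge that contains a heavy pair, choose one such pair as its \emph{core}. The \emph{parts} of that edge are its core and its remaining vertex. The parts of an edge without a core are its three vertices. An edge is \emph{good} if it has no medium pair and no two vertices in different parts are close. Two such vertices form a pair that is neither heavy nor medium, so
\begin{equation}\label{eq:light}
\text{vertices in different parts of a good edge have codegree at most }\eta D.
\end{equation}

We count the edges that have no medium pair but are not good.
\begin{itemize}
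\item An edge with a core is determined by the core and a vertex close to one of its ends, since the triples are distinct. There are at most $(3m/\delta)\cdot2B$ such edges.
\item An edge without a core contains a close pair of codegree at most $\eta D$. At most $6m/\delta$ vertices are non-isolated in $\Gamma$, so there are at most $(6m/\delta)B\eta D$ such edges.
\end{itemize}
Each count is at most $(6B\eta/\delta)|H|$. By~\eqref{eq:eta}, at least $(1-2\theta)|H|$ edges are good.

\paragraph{Step 2: Matching the Cores}
For a heavy pair $p$, let $x_pD$ be the number of good edges with core $p$. By (A1), (A2) and Edmonds' theorem, $x$ is a convex combination of matchings of $\Gamma$. Sample $Q$ matchings from it independently, and let $c_p$ of them contain $p$. Remove $p$ from some of them so that it remains in a fraction
\[
y_p=\frac1Q\min\big\{c_p,\lfloor(1-\theta)Qx_p\rfloor\big\}.
\]
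Since $\E|c_p/Q-x_p|\le1/(2\sqrt Q)$, we have $\E y_p\ge(1-\theta)x_p-2/\sqrt Q$. Using $\sum_px_p\le m$, the bound on the number of heavy pairs, and the choice of $Q$, we get $\E\sum_py_p\ge\sum_px_p-2\theta m$.

Apply Lemma~\ref{lem:merge} to obtain $N$. Let $\pi_p$ be the probability that $p\in N$, conditioned on the $Q$ matchings. Then
\begin{equation}\label{eq:pi}
\pi_p\le y_p\le(1-\theta)x_p,\qquad \E\sum_p\pi_p\ge\sum_px_p-3\theta m.
\end{equation}

\paragraph{Step 3: Rounding the Contracted Hypergraph}
Condition on the $Q$ matchings. Drop the good edges whose core has $y_p=0$. Every remaining core has $x_p\ge1/Q$. Regard the remaining good edges as sets of parts, forming a hypergraph $K$ with edges of size two or three.

For each part $P$ we define an indicator $I_P$ and a number $\mu_P$.
\begin{itemize}
\item For a core $p$, let $I_p$ indicate that $p\in N$, and put $\mu_p=x_p\ge1/Q$.
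\item For a single vertex $v$, let $I_v$ indicate that $N$ misses $v$, and put $\mu_v=\E I_v=1-\sum_{p\ni v}\pi_p\ge\theta$.
\end{itemize}
In both cases $\E I_P\le\mu_P$. The parts with $I_P=1$ are pairwise disjoint as vertex sets. Define
\[
t_e=\frac1D\prod_{P\text{ a part of }e}\frac{I_P}{\mu_P}\le\frac CD\qquad(e\in K).
\]
Every matching of $K$ in the support of $t$ is therefore a matching of $H$. By~\eqref{eq:light}, all pair weights of $t$ in $K$ are at most $C\eta\le\kappa(\theta)$.

The indicators of the parts of a good edge are independent, by Lemma~\ref{lem:merge}(ii). Hence $\E t_e=1/D$ if $e$ has no core, and the edges with core $p$ have total expected weight $\pi_p$. Averaging also over the $Q$ matchings and using~\eqref{eq:pi}, we obtain
\begin{equation}\label{eq:total}
\E|t|\ge(1-2\theta)m-3\theta m=(1-5\theta)m.
\end{equation}

It remains to control the loads, again conditioned on the $Q$ matchings. Let $K_P$ be the set of edges of $K$ that have $P$ as a part. For a core $p$ we have $|K_p|=D\mu_p$. For a single vertex $v$, (A1) gives
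\[
|K_v|\le D-D\sum_{p\ni v}x_p\le D\mu_v.
\]
The load of $P$ is at most
\[
Z_P=\sum_{e\in K_P}\frac1{D\mu_P}\prod_{P'\ne P\text{ a part of }e}\frac{I_{P'}}{\mu_{P'}},
\]
and $\E Z_P\le|K_P|/(D\mu_P)\le1$.

Each term of $Z_P$ lies in $[0,C/D]$. The terms of $e$ and $e'$ are independent unless some vertex $u\in e'\setminus P$ is close to a vertex of $e\setminus P$. Given $e$, there are at most $2B$ choices of $u$. By~\eqref{eq:light}, each lies in at most $\eta D$ edges of $K_P$. Therefore
\[
\sum_P\Var Z_P\le\sum_P|K_P|\cdot2B\eta D\cdot\frac{C^2}{D^2}\le6BC^2\eta\,m\le\theta^2m.
\]
Apply Observation~\ref{obs:trim} and then Lemma~\ref{lem:nibble}. By~\eqref{eq:total}, the resulting matching has expected size at least
\[
(1-\theta)\,\frac{1-6\theta}{1+2\theta}\,m\ge(1-9\theta)m\ge(1-\eps)m.
\]

All steps take polynomial time. In particular, each $\pi_p$ depends on a bounded number of random choices and can be computed by enumeration. \qed

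\section{Polynomial-Time Post-Processing}

The proof of Theorem~\ref{thm:main} uses the unknown matching $O\cap H$ twice. We can replace each use by an approximation, provided that $f$ is less convex. The streaming phase keeps its time and space bounds. The post-processing in this section is allowed polynomial working space.

\begin{theorem}\label{thm:poly}
Let $q=\frac98$ and let $D$ be a sufficiently large constant. From the set $H$ stored by Algorithm~\ref{alg}, a matching of expected size at least $\nu(G)/2.997$ can be computed in randomized polynomial time.
\end{theorem}
\begin{proof}
Let $O$ be a maximum matching of $G$. Build a matching $F$ greedily from the edges of $H$ with $r(e)>0$, in decreasing order of $r$. Each chosen edge blocks at most three edges of $O\cap H$, none with a larger value of $r$. Hence $3r(F)\ge r(O\cap H)$. Extend $F$ to a matching $M_1$ by Lemma~\ref{lem:extend}.

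Let $M_2$ be the output of Cygan's algorithm~\cite{Cygan} on $H$, so that $(\frac43+\eps)|M_2|\ge|O\cap H|$. Return the larger of $M_1$ and $M_2$.

For $q=\frac98$ we have $3\lambda<2.94<25\ln\frac98\le\alpha$. Lemma~\ref{lem:dual} then gives
\[
|O|\le\frac{\alpha}{1-\eps}\,\E|M_1|+\big(\tfrac43+\eps\big)\sigma|M_2|.
\]
As $\eps\to0$ and $D\to\infty$, the sum of the two coefficients tends to
\[
25\ln\tfrac98+\tfrac43\Big(25-24\big(\tfrac98\big)^{1/3}\Big)=2.9965\ldots<2.997.\qedhere
\]
\end{proof}

\section{Conclusions and Future Work}

The single-pass optimality of Greedy does not extend from graphs to hypergraphs: a deterministic algorithm storing $O(n)$ edges beats it for triples. Replacing each edge $uv$ of a bipartite graph by $\{u,u',v\}$, where $u'$ is a copy of $u$, transfers the bound of~\cite{AJX2} to \spp. The optimal ratio therefore lies between $\frac1{2.97}$ and $\frac12$. Most of our loss against the fractional ratio of about $\frac1{2.84}$ comes from the term $\sigma$, which pays for optimal edges that were stored.

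We leave open whether $\frac1k$ can be beaten for $k\ge4$, and whether $\frac13$ can be beaten with weights. For $k\ge4$, the cores may have three or more vertices, and Edmonds' theorem no longer describes how they can be packed.

\begin{thebibliography}{99}\small
\bibitem{AJX1} S. Assadi, M. Jiang, M. Xiang. Semi-streaming matching in a single pass I: A new framework for lower bounds via blueprints. arXiv:2607.14644, 2026.
\bibitem{AJX2} S. Assadi, M. Jiang, M. Xiang. Semi-streaming matching in a single pass II: Greedy is optimal. arXiv:2607.14656, 2026.
\bibitem{BS} A. Bernstein, C. Stein. Fully dynamic matching in bipartite graphs. ICALP, 2015.
\bibitem{BKK} S. Borst, D. Kashaev, Z. K. Koh. Online matching on 3-uniform hypergraphs. arXiv:2402.13227, 2024.
\bibitem{BN} N. Buchbinder, J. Naor. Online primal-dual algorithms for covering and packing. \emph{Math. Oper. Res.} 34, 2009.
\bibitem{CVZ} C. Chekuri, J. Vondr\'ak, R. Zenklusen. Multi-budgeted matchings and matroid intersection via dependent rounding. SODA, 2011.
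\bibitem{Cygan} M. Cygan. Improved approximation for 3-dimensional matching via bounded pathwidth local search. FOCS, 2013.
\bibitem{Edmonds} J. Edmonds. Maximum matching and a polyhedron with 0,1-vertices. \emph{J. Res. Nat. Bur. Standards} 69B, 1965.
\bibitem{FKMSZ} J. Feigenbaum, S. Kannan, A. McGregor, S. Suri, J. Zhang. On graph problems in a semi-streaming model. \emph{Theoret. Comput. Sci.} 348, 2005.
\bibitem{FSPHK} S M Ferdous, B. Samineni, A. Pothen, M. Halappanavar, B. Krishnamoorthy. Semi-streaming algorithms for weighted $k$-disjoint matchings. arXiv:2311.02073, 2023.
\bibitem{Furedi} Z. F\"uredi. Maximum degree and fractional matchings in uniform hypergraphs. \emph{Combinatorica} 1, 1981.
\bibitem{GW} M. Ghaffari, D. Wajc. Simplified and space-optimal semi-streaming $(2+\eps)$-approximate matching. SOSA, 2019.
\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz, A. Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
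\bibitem{Kahn} J. Kahn. A linear programming perspective on the Frankl--R\"odl--Pippenger theorem. \emph{Random Structures Algorithms} 8, 1996.
\bibitem{KK} J. Kahn, P. M. Kayll. Fractional v.\ integral covers in hypergraphs of bounded edge size. \emph{J. Combin. Theory Ser. A} 78, 1997.
\bibitem{LW} R. Levin, D. Wajc. Streaming submodular matching meets the primal-dual method. SODA, 2021.
\bibitem{PS} A. Paz, G. Schwartzman. A $(2+\eps)$-approximation for maximum weight matching in the semi-streaming model. \emph{ACM Trans. Algorithms} 15, 2019.
\bibitem{RFPUS} H. Reinst\"adtler, S M Ferdous, A. Pothen, B. U\c{c}ar, C. Schulz. Semi-streaming algorithms for hypergraph matching. arXiv:2502.13636, 2025.
\bibitem{TU} T. Tr\"obst, R. Udwani. Almost tight bounds for online hypergraph matching. arXiv:2402.08775, 2024.
\end{thebibliography}

\end{document}
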